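# Asymptotic stability of dark solitons and their chains for general nonlinearities and all subsonic speeds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional nonlinear Schrödinger equation with $|\Psi|\to1$ at infinity, for an arbitrary $C^3$ nonlinearity that is defocusing at the background. We prove that every subsonic soliton satisfying the classical criterion $dP/dc<0$ is asymptotically stable in the energy space. So is every well-separated chain of such solitons ordered by speed. Black solitons are included, and no smallness, integrability or spectral assumption is made. The key step is to show that the linearization at any subsonic soliton has no nonzero eigenvalue on the imaginary axis.

## 1. Introduction

Consider
$$i\Psi_t+\Psi_{xx}+f(|\Psi|^2)\Psi=0,\qquad x\in\mathbb R, \tag{NLS}$$
where $f\in C^3([0,\infty))$ is real, $f(1)=0$ and $f'(1)<0$. Nothing else is assumed about $f$. Put $F(\rho)=\int_\rho^1f$, and let $c_s=\sqrt{-2f'(1)}$ be the speed of sound. For a function $u$ write
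$$\rho=|u|^2,\qquad j=\operatorname{Im}(\bar uu'),\qquad \mathfrak e(u)=|u'|^2+(1-\rho)^2 .$$
The energy space is $\mathcal E=\{u\in H^1_{loc}:\int\mathfrak e(u)<\infty\}$. The energy and the momentum (in the form of [BGSS]) are
$$E(u)=\int|u'|^2+F(\rho),\qquad P(u)=\lim_{R\to\infty}\Big(\int_{-R}^Rj-\arg u(R)+\arg u(-R)\Big)\in\mathbb R/2\pi\mathbb Z .$$
If $u=\sqrt\rho\,e^{i\varphi}$ does not vanish, $P(u)$ is the class of $\widetilde P(u)=\int(\rho-1)\varphi'$.

A *soliton* is a nonconstant $U\in\mathcal E$ such that $U(x-ct)$ solves (NLS) for some $|c|<c_s$. It is *black* if it has a zero. Each soliton lies on a local $C^1$ branch $c\mapsto U_c$ (see §2.3), and we write $P(c)=P(U_c)$.

### Previous results

*Orbital stability.* A single soliton is orbitally stable if $P'(c)<0$ and unstable if $P'(c)>0$ (Barashenkov [Ba], Lin [L], Di Menza–Gallo [DG], Chiron [C]). Ordered chains are orbitally stable for the Gross–Pitaevskii equation $f=1-\rho$ with nonzero speeds (Béthuel–Gravejat–Smets [BGS1]). Berthoumieu [B1] proved this for a general class of $f$ when all speeds are close to $c_s$.

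*Asymptotic stability, integrable case.* For $f=1-\rho$ it was proved by Béthuel–Gravejat–Smets [BGS2] for $c\ne0$ and by Gravejat–Smets [GS] for $c=0$. Kowalczyk–Martel [KM] gave a new proof of the underlying Liouville theorem. Holmer–Malik [HM] obtained direct estimates and strong local convergence for $c\neq0$. Cuccagna–Jenkins [CJ] treated multi-solitons in weighted spaces by inverse scattering.

*Asymptotic stability, general $f$.* Berthoumieu [B2] proved it for small solitons, that is, for $c$ close to $c_s$, under further smoothness and structural hypotheses on $f$. The restriction on $c$ is needed there for the coercivity of a virial form. A sequel by the same author, described in [HM, §1.1], treats well-prepared chains.

To my knowledge, no asymptotic stability result was available for large or black solitons of a non-integrable equation (NLS). This includes the quintic equation $f=1-\rho^2$, whose black soliton is known to be orbitally stable [AC].

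### Results

Fix $N\ge1$ solitons $U^1,\dots,U^N$ with speeds $c_1<\dots<c_N$, branches $U^k_c$ and momenta $P_k(c)$. Fix $\sigma$ with $\max|c_k|<\sigma<c_s$. For $a,\theta\in\mathbb R^N$ let
$$\begin{aligned}d(u;a,\theta)={}&\Big\|u'-\sum_ke^{i\theta_k}(U^k)'(\cdot-a_k)\Big\|_{L^2}+\Big\|1-|u|^2-\sum_k\big(1-|U^k|^2\big)(\cdot-a_k)\Big\|_{L^2}\\&+\sum_k\big|u(a_k)-e^{i\theta_k}U^k(0)\big|.\end{aligned}$$
Let $\mathcal T(\alpha)$ be the set of $u\in\mathcal E$ such that $d(u;a,\theta)<\alpha$ for some $a,\theta$ with $a_{k+1}-a_k>1/\alpha$ for all $k<N$. For $N=1$ this is the usual energy neighbourhood of the orbit of $U$, and we write $d(u,U)=d(u;0,0)$.

**Theorem 1.** *Assume $P_k'(c_k)<0$ for all $k$. For every $\alpha>0$ there is $\alpha_0>0$ with the following property. If $\Psi(0)\in\mathcal T(\alpha_0)$, then $\Psi(t)$ exists and belongs to $\mathcal T(\alpha)$ for all $t\geq0$. Moreover there are speeds $c_k^+$ with $|c_k^+-c_k|<\alpha$ and $C^1$ functions $a_k,\theta_k$ such that*
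$$u_k(t)=e^{-i\theta_k(t)}\Psi(t,\cdot+a_k(t))\qquad\text{and}\qquad V_k=U^k_{c_k^+}$$
*satisfy the following as $t\to+\infty$:*

* *(a) $a_k'(t)\to c_k^+$ and $\theta_k'(t)\to0$.*
* *(b) $u_k(t)\to V_k$ locally uniformly, and $\partial_xu_k\rightharpoonup V_k'$, $1-|u_k|^2\rightharpoonup1-|V_k|^2$ weakly in $L^2$.*
* *(c) $\int_t^{t+1}\|u_k(s)-V_k\|_{H^1(-R,R)}^2\,ds\to0$ for every $R$.*
* *(d) $\sup_{|x|\le\sigma t}\big|1-|\Psi(t,x)|^2-\sum_k\big(1-|V_k(x-a_k(t))|^2\big)\big|\to0$.*

By the instability results quoted above, the hypothesis is sharp for a single soliton, apart from the borderline case $P'(c)=0$. The sign of $P'$ is in fact needed only to keep the solution close to the chain.

**Theorem 2.** *Assume only that no $P_k$ is constant on a nontrivial interval of its local branch. There is $\alpha>0$ such that every solution that stays in $\mathcal T(\alpha)$ for all $t\ge0$ satisfies (a)–(d) for some $c_k^+,a_k,\theta_k$.*

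The linearization of (NLS) at a soliton $U$ of speed $c$, in the moving frame, is
$$\mathcal LW=i\big(W''+f(|U|^2)W+2f'(|U|^2)\operatorname{Re}(\bar UW)U\big)+cW'.$$
It is a real operator on $\mathbb R^2$-valued functions. Its eigenvalues are by definition those of its complexification. Its essential spectrum is $i\mathbb R$.

**Theorem 3.** *For every $f$ and every soliton, stable or not, $\mathcal L$ has no $L^2$ eigenvalue in $i\mathbb R\setminus\{0\}$.*

For the standard defocusing models the hypothesis of Theorem 1 always holds.

**Corollary 4.** *Let $f(\rho)=\sum_{p=1}^Db_p(1-\rho^p)$, with $b_p\geq0$ not all zero. This includes the quintic and the defocusing cubic–quintic equations. For each $|c|<c_s$ there is exactly one soliton up to translation and phase, and Theorem 1 applies to all speeds $-c_s<c_1<\dots<c_N<c_s$.*

We obtain no rate of convergence. Our orbital stability statement is qualitative, whereas [BGS1, B1] give linear bounds in their settings.

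### Method

The general scheme, monotonicity followed by a Liouville theorem, is due to Martel–Merle [MM] and Martel–Merle–Tsai [MMT]. It was adapted to dark solitons in [BGS1, BGS2]. We replace the coercive virial form by Theorem 3. Spectral information has been used in a similar role for other equations by Mizumachi [Mi] and by Bae–Cuccagna–Del Santo–Maeda [BCDM].

The idea of propagating positivity inward from infinity comes from the work of Collot–Germain–Pacherie [CGP] on bright ground states. For a moving dark soliton the eigenvalue equation has complex coefficients, so its solutions have no sign. The new ingredient is a cone defined by four Hermitian forms, which is invariant thanks to the Binet–Cauchy identity (Lemma 3.1).

## 2. Preliminaries

### 2.1. The Cauchy problem

We use the standard local theory [Z, G]. Each $u_0\in\mathcal E$ generates a unique maximal solution in $u_0+C(I;H^1)$, and $E$ is conserved. The solution continues as long as $\int\mathfrak e(\Psi)$ stays bounded; this quantity controls $\|\Psi\|_\infty$. On compact time intervals the solution is a limit, in $u_0+C_tH^1$, of solutions in $C_tH^2_{loc}$. This approximation justifies the integral identities below.

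A family of solutions with $\int\mathfrak e$ uniformly bounded has $\Psi_x$ bounded in $L^2$ and $\Psi_t$ bounded in $H^{-1}$. It is therefore uniformly equicontinuous in $(t,x)$. Any locally uniform limit solves (NLS) in distributions. It coincides with the solution above with the same data, because their difference lies in $L^\infty_{loc}H^1$ and vanishes by the $L^2$ estimate and Gronwall's lemma.

### 2.2. Conservation laws

Solutions satisfy
$$\rho_t+2j_x=0,\qquad j_t+S_x=0,\qquad S=2|\Psi_x|^2-\tfrac12\rho_{xx}-\rho f(\rho)-F(\rho). \tag{2.1}$$
Where $\Psi=\sqrt\rho e^{i\varphi}\ne0$, we also have $\varphi_t=-\varphi_x^2+f+\frac12(\ln\rho)_{xx}+\rho_x^2/(4\rho^2)$. Hence the momentum density $q=j-\varphi_x=(\rho-1)\varphi_x$ has flux
$$\begin{aligned}T&=S+\varphi_t=T_0+\tfrac12(\ln\rho+1-\rho)_{xx},\\ T_0&=(2\rho-1)\varphi_x^2+\Big(2+\frac1\rho\Big)\frac{\rho_x^2}{4\rho}+(1-\rho)f-F.\end{aligned}\tag{2.2}$$

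### 2.3. Solitons

The profile equation is $\mathcal G_c(U):=i(U''+f(|U|^2)U)+cU'=0$. For any solution of this ODE, $2j-c\rho$ and $|U'|^2-F(\rho)$ are constant, and
$$\rho''=2|U'|^2-2\rho f(\rho)-2cj. \tag{2.3}$$
For a soliton this gives $2j=c(\rho-1)$, $|U'|^2=F(\rho)$ and
$$\rho'^2=N_c(\rho):=4\rho F(\rho)-c^2(1-\rho)^2,\qquad \rho''=\tfrac12N_c'(\rho). \tag{2.4}$$
Thus $\rho$ is homoclinic to the saddle $\rho=1$, whose exponents are $\pm\nu$ with $\nu=\sqrt{c_s^2-c^2}$. After a translation, $\rho$ is even, $\rho'\neq0$ on $(0,\infty)$, $\rho''(0)\ne0$, and $\rho(0)$ is a simple zero of $N_c$. Also $1-\rho$ has a constant sign. The soliton is black exactly when $\rho(0)=0$, which forces $c=0$ and $F(0)>0$.

The branch through a soliton $U$ of speed $c_*$ is obtained by continuing this simple zero. In the black case one solves $c=2r\sqrt{F(r^2)}/(1-r^2)$ for a small real $r$, and takes $U_c(0)=r$, $U_c'(0)=-i\sqrt{F(r^2)}$, up to a fixed phase. We restrict $c$ to a small compact interval around $c_*$. By the stable manifold theorem there is $\kappa>0$ such that
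$$|1-\rho_c|+|U_c'|+|U_c''|+|\partial_c\rho_c|+|\partial_cU_c'|\le Ce^{-\kappa|x|},\qquad\rho_c=|U_c|^2. \tag{2.5}$$
Differentiating the profile equation, and integrating by parts for the last identity, gives
$$\mathcal LU'=\mathcal L(iU)=0,\qquad\mathcal L\partial_cU=-U',\qquad\frac d{dc}E(U_c)=cP'(c). \tag{2.6}$$

### 2.4. Modulation

Let $\langle u,g\rangle=\operatorname{Re}\int u\bar g$. The functions $U'$ and $iU$ are $\mathbb R$-linearly independent on $(-1,1)$. Choose $g_1,g_2\in C_c^\infty(-1,1)$ dual to them. By a $c$-dependent translation and phase, normalize the branch so that $\langle U_c-U,g_i\rangle=0$. We do this for each $U=U^k$.

Suppose $\Psi(t)\in\mathcal T(\alpha)$ on a time interval, with $\alpha$ small. The parameters in the definition of $\mathcal T(\alpha)$ are determined up to $O(\alpha)$, the phases modulo $2\pi$. Since $\Psi\in C^1_tH^{-1}_{loc}$, the implicit function theorem gives $C^1$ functions $a_k,\theta_k$ with
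$$d(\Psi(t);a(t),\theta(t))\le C\alpha,\qquad a_{k+1}-a_k\ge\frac1{2\alpha},\qquad\langle u_k(t)-U^k,g_i\rangle=0. \tag{2.7}$$

Drop the index $k$, and let $y$ be the space variable of $u=u_k$. For any fixed $c$ on the branch, $\varepsilon=u-U_c$ satisfies
$$\varepsilon_t=\mathcal G_c(U_c+\varepsilon)-\mathcal G_c(U_c)+(a'-c)u_y-i\theta'u. \tag{2.8}$$
Pairing with $g_1,g_2$ gives
$$|a'-c|+|\theta'|\le C\|\varepsilon\|_{L^2(-1,1)}. \tag{2.9}$$
Therefore $\varepsilon_t=i\varepsilon_{yy}+a'\varepsilon_y+r$, with $\|r\|_{L^2(-R,R)}\le C_R\|\varepsilon\|_{L^2(-R,R)}$ for $R\geq1$. For real $\chi\in C_c^\infty(-R,R)$ put $\mathcal J_\chi=\int\chi\operatorname{Im}(\bar\varepsilon\varepsilon_y)$. Integration by parts yields the local smoothing estimate
$$|\mathcal J_\chi|+\Big|\frac d{dt}\mathcal J_\chi-2\int\chi'|\varepsilon_y|^2\Big|\le C_{\chi,R}\|\varepsilon\|_{L^2(-R,R)}\|\varepsilon\|_{H^1(-R,R)}. \tag{2.10}$$

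## 3. Proof of Theorem 3

Suppose $\mathcal LW=\lambda W$ with $\lambda=i\omega$, $\omega\in\mathbb R\setminus\{0\}$ and $0\ne W\in L^2$. By the ODE, $W\in H^2\cap C^4$. In this section $\rho=|U|^2$.

### 3.1. Reduction to a scalar equation

In the moving frame, (2.1) becomes $\rho_t+m_x=0$ and $m_t+\Sigma_x=0$, where $m=2j-c\rho$ and $\Sigma=2S-4cj+c^2\rho$. Where $\rho>0$,
$$\Sigma=\frac{m^2+\rho_x^2}\rho-\rho_{xx}-2(\rho f+F).$$
On the soliton, $m=-c$ and $\Sigma$ is constant.

Let $n,\hat m,\hat\Sigma$ be the linearizations of $\rho,m,\Sigma$ at $U$ in the direction $W$, extended complex-linearly. They are defined on all of $\mathbb R$, also for a black soliton, with $\hat m\in C^2\cap L^2$ and $\hat\Sigma\in C^1$. They satisfy
$$\lambda n=-\hat m',\qquad\lambda\hat m=-\hat\Sigma'. \tag{3.1}$$
Where $\rho>0$ we have $\hat\Sigma=-2c\hat m/\rho+\mathcal Kn$, with
$$\mathcal Kn=-n''+\frac{2\rho'}\rho n'-\Big(\frac{c^2+\rho'^2}{\rho^2}+2\rho f'(\rho)\Big)n .$$
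Since $m$ and $\Sigma$ are constant on the soliton, $\mathcal K\rho'=0$.

Introduce the fluid displacement $\xi=\hat m/(\lambda\rho)$, so that $n=-(\rho\xi)'$. Because $\mathcal K\rho'=0$, every function $\xi$ satisfies
$$\mathcal K\big((\rho\xi)'\big)=L\xi',\qquad Lg:=-(\rho g')'+\Big(\frac{3\rho'^2-c^2}\rho-3\rho''-2\rho^2f'(\rho)\Big)g.$$
Applying this identity to $1/\rho$ shows that $L(\rho'/\rho^2)=0$. For our $\xi$ we get $\hat\Sigma=-2c\lambda\xi-L\xi'$, and (3.1) becomes
$$(L\xi')'+2ic\omega\,\xi'+\omega^2\rho\,\xi=0. \tag{3.2}$$

The function $\xi$ is square integrable near $\pm\infty$. It does not vanish identically on either half-line. Otherwise the linearizations of $\rho$ and $j$ would vanish there, so $W$ would be a constant multiple of the phase mode $iU$ there. As $W\in L^2$, the multiple would be zero, and then $W\equiv0$ by ODE uniqueness.

### 3.2. The invariant cone

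On $(0,\infty)$ put $\psi=|\rho'|/\rho^2>0$, $b=1/(\rho\psi^2)>0$ and $\gamma=-c\omega$. Define
$$y_1=\xi,\qquad y_2=-\xi'/\psi,\qquad y_3=\rho(\psi\xi''-\psi'\xi'),\qquad y_4=L\xi'-i\gamma\xi.$$
Since $L\psi=0$, we have $y_3'=-\psi L\xi'$. So (3.2) is the system
$$-y_1'=\psi y_2,\quad-y_2'=by_3,\quad-y_3'=\psi(y_4+i\gamma y_1),\quad-y_4'=\omega^2\rho y_1+i\gamma\psi y_2. \tag{3.3}$$
For complex numbers write $z\cdot w=\operatorname{Re}(\bar zw)$ and $z\wedge w=\operatorname{Im}(\bar zw)$. Set
$$Q_1=y_1\cdot y_2,\qquad Q_2=y_1\cdot y_3,\qquad Q_3=y_2\cdot y_3+y_1\cdot y_4,\qquad Q_4=y_2\cdot y_4.$$

**Lemma 3.1.** *The solutions of (3.2) on $(0,\infty)$ that are square integrable near $+\infty$ form a complex line. For each nonzero such solution, $Q_1,\dots,Q_4$ are positive and decreasing on $(0,\infty)$.*

*Proof. Step 1: positivity near infinity.* The coefficients of (3.2) converge exponentially, and $L$ tends to $-\partial^2+\nu^2$. The function $e^{ikx}$ solves the limiting equation when
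$$k^4+\nu^2k^2+2c\omega k-\omega^2=0. \tag{3.4}$$
This polynomial is strictly convex on $\mathbb R$ and negative at $0$. So it has two simple real roots and one nonreal conjugate pair.

Write the decaying exponential as $e^{-\mu x}$, with $\mu=\mu_1+i\mu_2$ and $\mu_1>0$. The polynomial factors as
$$(k^2+2\mu_2k+|\mu|^2)(k^2-2\mu_2k-\omega^2/|\mu|^2).$$
Comparing the coefficients of $k^2$ gives
$$\mu_1^2-3\mu_2^2=\nu^2+\omega^2/|\mu|^2>\nu^2. \tag{3.5}$$

By Levinson's theorem [CL, Ch. 3, §8], an integrable perturbation of a constant system with distinct eigenvalues has a basis of solutions asymptotic to the unperturbed exponential solutions. Hence the solutions that are square integrable near $+\infty$ form a line. The nonzero ones decay exponentially and satisfy $\xi^{(l)}/\xi\to(-\mu)^l$ for $l\le3$.

We have $\psi'/\psi\to-\nu$, and (3.4) reads $\mu^2(\mu^2-\nu^2)=\omega^2+2i\gamma\mu$. Therefore
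$$\frac{\psi y_2}\xi\to\mu,\qquad\frac{y_3}{\psi\xi}\to\mu(\mu-\nu),\qquad\frac{y_4}\xi\to\frac{\omega^2}\mu+i\gamma=\frac12\Big(\mu(\mu^2-\nu^2)+\frac{\omega^2}\mu\Big).$$
It follows that
$$\frac{\psi Q_1}{|\xi|^2}\to\mu_1,\qquad\frac{Q_2}{\psi|\xi|^2}\to\mu_1^2-\mu_2^2-\nu\mu_1,\qquad\frac{Q_3}{|\xi|^2}\to|\mu|^2(\mu_1-\nu)+\frac{\omega^2\mu_1}{|\mu|^2},$$
$$\frac{2\psi Q_4}{|\xi|^2}\to|\mu|^2(\mu_1^2-\mu_2^2-\nu^2)+\frac{\omega^2(\mu_1^2-\mu_2^2)}{|\mu|^2}.$$
All four limits are positive by (3.5). For the second one, (3.5) gives $\mu_1^2-\mu_2^2-\nu\mu_1>\frac13(2\mu_1-\nu)(\mu_1-\nu)>0$.

*Step 2: propagation.* By (3.3),
$$-(y_1\wedge y_4)'=\psi\,(y_2\wedge y_4+\gamma Q_1)=-(y_2\wedge y_3)'.$$
Both $y_1\wedge y_4$ and $y_2\wedge y_3$ are $O(|\xi|^2)$ at infinity, so they are equal. The Binet–Cauchy identity in the plane then gives
$$Q_1\,(y_3\cdot y_4)-Q_2Q_4=(y_1\wedge y_4)(y_2\wedge y_3)=(y_1\wedge y_4)^2\ge0. \tag{3.6}$$
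In the derivatives of the $Q_i$, all terms containing $\gamma$ cancel:
$$\begin{aligned}-Q_1'&=\psi|y_2|^2+bQ_2,&-Q_2'&=\psi Q_3,\\-Q_3'&=\omega^2\rho|y_1|^2+b|y_3|^2+2\psi Q_4,\qquad&-Q_4'&=\omega^2\rho\,Q_1+b\,y_3\cdot y_4.\end{aligned}$$
Let $(x_0,\infty)$ be the maximal interval on which all $Q_i$ are positive. On it $y_3\cdot y_4>0$ by (3.6), so all $Q_i$ are decreasing. If $x_0>0$, they are therefore positive at $x_0$, contradicting maximality. ∎

### 3.3. Conclusion

The reflected function $\xi(-x)$ solves (3.2) with $c$ replaced by $-c$, so Lemma 3.1 applies to it too.

*Suppose $\rho(0)>0$.* Then $\xi$ is $C^2$ across $0$, while $\psi(0+)=0$ and $\psi'(0+)>0$. Hence
$$0<Q_2(0+)=-\rho(0)\,\psi'(0+)\;\xi(0)\cdot\xi'(0),$$
so $\xi(0)\cdot\xi'(0)<0$. The reflected function gives the opposite inequality, a contradiction.

*Suppose $\rho(0)=0$.* Then $c=\gamma=0$, and the line in Lemma 3.1 is spanned by a real solution. For a real solution, $Q_1,Q_2,Q_4>0$ says that $y_1,\dots,y_4$ have the same sign. By (3.3), $|y_1|$ and $|y_4|$ are then positive and decreasing.

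Now $L\xi'=-\hat\Sigma$ extends continuously across $0$. Its value there is nonzero, and we normalize it to be $1$. Then $\xi$ is positive and decreasing on $(0,\infty)$. Reflection changes the sign of $L\xi'$, so $-\xi(-x)$ is also positive and decreasing on $(0,\infty)$. Thus $\xi(0-)<0<\xi(0+)$, the limits being possibly infinite.

The $C^2$ function $\rho\xi=\hat m/\lambda$ therefore changes sign at $0$, so it vanishes there. Its derivative $-n$ also vanishes at $0$, because $U(0)=0$. Since $\rho''(0)>0$, the quotient $\xi$ has a finite two-sided limit at $0$. This contradiction proves Theorem 3. ∎

## 4. A linear Liouville theorem

Fix a soliton $U$ and $0<\delta<\kappa$. Let $L^2_\delta=L^2(e^{\delta|y|}dy)$, with corresponding Sobolev spaces $H^s_\delta$. Let $Y$ be the real Hilbert space with norm
$$\|W\|_Y^2=|W(0)|^2+\|W'\|^2_{L^2_\delta}+\|\operatorname{Re}(\bar UW)\|_{L^2_\delta}^2.$$
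Its elements are bounded and have limits at $\pm\infty$. It contains $U'$, $iU$ and $\partial_cU$. For a function $\phi\ge0$ of time, write $[\phi]=\sup_{t\in\mathbb R}\int_t^{t+1}\phi$.

**Lemma 4.1.** *The kernel of $\mathcal L$ in $Y$ is spanned by $U'$ and $iU$.*

*Proof.* Let $\mathcal LW=0$ and $n=2\operatorname{Re}(\bar UW)$. The linearizations of the two first integrals in §2.3 are constant and belong to $L^2$, so they vanish. Linearizing (2.3) then gives $n''=\frac12N_c''(\rho)n$. The $L^2$ solutions of this equation are the multiples of $\rho'$. After subtracting a multiple of $U'$ from $W$, the linearizations of $\rho$ and $j$ both vanish. Then $W$ is a constant multiple of $iU$ on $(0,\infty)$, hence everywhere. ∎

**Proposition 4.2.** *Let $\ell$ be a bounded linear form on $Y$ with $\ell(\partial_cU)\neq0$. Suppose that, on $\mathbb R\times\mathbb R$,*
$$W_t=\mathcal LW+\beta_1(t)U'+\beta_2(t)\,iU,\qquad\big[\|W\|_Y^2+\beta_1^2+\beta_2^2\big]<\infty,$$
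*and that $\langle W,g_1\rangle=\langle W,g_2\rangle=\ell(W)=0$ for almost every $t$. Then $W=0$.*

*Proof.* By mollifying in time, we may assume that $W:\mathbb R\to Y$ and the $\beta_i$ are smooth and bounded with all derivatives. The same is then true of $Z:=\mathcal LW=W_t-\beta_1U'-\beta_2iU$.

Since $W'$ and $Z-iW''$ belong to $L^2$, the limits of $Z$ at $\pm\infty$ vanish. Hardy's inequality gives $\|Z\|_{L^2_\delta}\le C\|Z'\|_{L^2_\delta}$. By (2.6), $Z_t=\mathcal LZ$. Hence $Z$ and its time derivatives are bounded in $H^2_\delta$.

Fix a real $\omega\ne0$ and complexify. Choose $\delta'\in(0,\delta]$ such that (3.4) has no root with $|\operatorname{Im}k|=\delta'/2$. At each of $\pm\infty$, $\mathcal L-i\omega$ tends to a constant-coefficient elliptic operator whose symbol has the polynomial (3.4) as determinant. These symbols are invertible on the lines $\operatorname{Im}k=\pm\delta'/2$, with inverses $O((1+|k|)^{-2})$. Plancherel's theorem and a partition of unity give, for some $R$ and all $V\in H^2_{\delta'}$,
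$$\|V\|_{H^2_{\delta'}}\le C\|(\mathcal L-i\omega)V\|_{L^2_{\delta'}}+C\|V\|_{H^1(-R,R)}.$$
By Theorem 3, $\mathcal L-i\omega$ is injective. Rellich's theorem therefore removes the last term:
$$\|V\|_{H^2_{\delta'}}\le C_\omega\|(\mathcal L-i\omega)V\|_{L^2_{\delta'}}. \tag{4.1}$$

Let $\phi(t)$ be a Schwartz function with Fourier support in $[\omega-s,\omega+s]$, and put $Z^\phi=\phi*_tZ$. By (4.1) and Bernstein's inequality,
$$\sup_t\|Z^\phi\|_{L^2_{\delta'}}\le C_\omega\sup_t\|(\partial_t-i\omega)Z^\phi\|_{L^2_{\delta'}}\le C_\omega'\,s\,\sup_t\|Z^\phi\|_{L^2_{\delta'}}.$$
So $Z^\phi=0$ when $s$ is small. The time Fourier transform of $Z$ is thus supported at $0$. Being bounded, $Z$ is independent of $t$.

Now $\mathcal LZ=0$ and $Z\in L^2$, so $Z=\tau U'$ for a constant $\tau$, by Lemma 4.1. Then $W+\tau\partial_cU$ lies in the kernel of $\mathcal L$ and is orthogonal to $g_1,g_2$, so it vanishes. Finally $\ell(W)=0$ gives $\tau=0$. ∎

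## 5. A nonlinear Liouville theorem

**Proposition 5.1.** *Let $U$ be any soliton, of speed $c_*$, and let $\delta_*>0$. There is $\alpha_*>0$ with the following property. Let $\Psi$ be a solution defined for all $t\in\mathbb R$, and let $u(t)=e^{-i\theta(t)}\Psi(t,\cdot+a(t))$ with $a,\theta$ Lipschitz. Assume that $d(u(t),U)\le\alpha_*$ and $\langle u(t)-U,g_i\rangle=0$ for all $t$, and that*
$$\Big[\int e^{\delta_*|y|}\mathfrak e(u)\,dy\Big]<\infty.$$
*Then $u(t)\equiv U_c$ for some $c$ on the branch.*

We will use the following elementary fact twice.

**(★)** *If $X'\ge D-\phi$ and $|X|\le C_0D$ on $\mathbb R$, with $D,\phi\geq0$ and $[D]<\infty$, then $[D]\le C[\phi]$, where $C$ depends only on $C_0$.*

To prove it, multiply by $e^{-|t-t_0|/(2C_0)}$, integrate by parts, and take the supremum over $t_0$.

*Proof of Proposition 5.1.* Let $c$ be close to $c_*$, $\varepsilon=u-U_c$ and $n=|u|^2-\rho_c$. Steps 1 and 2 produce constants $\delta,B,C$, independent of $u$ and $c$, such that
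$$\Big[\|\varepsilon\|_\infty^2+\|\varepsilon_y\|_{L^2_\delta}^2+\|n\|^2_{L^2_\delta}\Big]\le C\,\mathcal N(\varepsilon)^2,\qquad\mathcal N(\varepsilon)^2:=\big[\|\varepsilon\|^2_{L^2(-B,B)}\big]. \tag{5.1}$$

*Step 1: the far field.* For $|y|\ge A$, with $A$ large, write $u=\sqrt\rho e^{i\varphi}$ and $v=\varphi_y$. Let $v_c$ be the corresponding function for $U_c$. With $\mathsf h(\rho,\rho_y,v)=\rho_y^2/(4\rho)+\rho v^2+F(\rho)$, the equation reads
$$\rho_t=a'\rho_y-(\mathsf h_v)_y,\qquad v_t=a'v_y-\big(\mathsf h_\rho-(\mathsf h_{\rho_y})_y\big)_y.$$
Put $w=v-v_c$ and $z=(n,n_y,w)$. Subtracting from $\mathsf h$ its first-order Taylor polynomial at the soliton leaves
$$H(y,z)=\frac{(z_2-z_1\rho_c'/\rho_c)^2}{4(\rho_c+z_1)}+(\rho_c+z_1)z_3^2+2v_cz_1z_3+F(\rho_c+z_1)-F(\rho_c)+f(\rho_c)z_1.$$
Let $H_i=\partial H/\partial z_i$, and let $H_0$ be the derivative in $y$ at fixed $z$. Then
$$n_t=a'n_y-(H_3)_y+(a'-c)\rho_c',\qquad w_t=a'w_y-\big(H_1-(H_2)_y\big)_y+(a'-c)v_c'.$$
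We integrate by parts and use $z_y\cdot\nabla_zH=\frac d{dy}H-H_0$. For $\chi$ supported in $|y|\geq A$, this gives
$$\begin{aligned}\frac d{dt}\int\chi nw={}&\int\chi'\big(z\cdot\nabla_zH-H+n_yH_2-a'nw\big)+\int\chi''nH_2\\&-\int\chi H_0+(a'-c)\int\chi(\rho_c'w+v_c'n).\end{aligned}\tag{5.2}$$

The function $H$ is a polynomial of degree two in $(z_2,z_3)$, and $z_1$ is uniformly small. So the first bracket in (5.2) equals
$$\tfrac34n_y^2+w^2+\tfrac14c_s^2n^2-c_*nw+o(1)|z|^2,$$
where $o(1)\to0$ as $1/A+\alpha_*+|c-c_*|\to0$. Since $|c_*|<c_s$, it is at least $5\kappa_0|z|^2$ for some $\kappa_0>0$. Similarly $|H_2|\le|z|$ and $|H_0|\le Ce^{-\kappa|y|}|z|^2$.

Fix $0<\delta<\min(\kappa_0,\kappa,\delta_*)$. Let $\zeta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,A]$ and to $1$ on $[A+1,\infty)$. Take $\chi$ odd with $\chi'=\zeta(|y|)^2e^{\delta|y|}$, so that $|\chi|\le\chi'/\delta$. Put $D=\int\chi'|z|^2$ and $B=A+2$. By hypothesis $[D]<\infty$, which justifies (5.2) for this $\chi$ by truncation.

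The last three terms of (5.2) are bounded in absolute value, respectively, by
$$2\kappa_0D+C\|\varepsilon\|^2_{L^2(-B,B)},\qquad C\delta^{-1}e^{-\kappa A}D,\qquad\kappa_0D+C|a'-c|^2.$$
The first bound uses $|\chi''|\le\delta\chi'+2\zeta\zeta'e^{\delta|y|}$, Young's inequality and $|n|\le C|\varepsilon|$. Fix $A$ so large that the second is at most $\kappa_0D$. With (2.9) we obtain
$$\frac d{dt}\int\chi nw\ge\kappa_0D-C\|\varepsilon\|_{L^2(-B,B)}^2,\qquad\Big|\int\chi nw\Big|\le D/\delta.$$
By (★), $[D]\le C\mathcal N(\varepsilon)^2$.

*Step 2: the core.* For $|y|\ge A$ we have $u_y/u=\rho_y/(2\rho)+iv$. Hence, in this region,
$$|(\varepsilon/U_c)_y|\le C|z|,\qquad|\varepsilon_y|\le C\big(|z|+e^{-\kappa|y|}|\varepsilon|\big). \tag{5.3}$$
Apply (2.10) with a new weight $\chi\in C_c^\infty(-B,B)$ equal to $y$ on $[-A-1,A+1]$. With $D_1=\|\varepsilon\|^2_{H^1(-B,B)}$, (5.3) gives
$$\mathcal J_\chi'\ge D_1-C\big(D+\|\varepsilon\|^2_{L^2(-B,B)}\big),\qquad|\mathcal J_\chi|\le CD_1.$$
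By (★), $[D_1]\le C\mathcal N(\varepsilon)^2$. Integrating (5.3) over $|y|\ge A+1$ now gives (5.1).

*Step 3: choice of the speed.* By the decay hypothesis and (2.1), the quantities $M(u)=\int(1-\rho)$ and $J(u)=\int j$ are finite and constant for almost every $t$. On the branch, $J(U_c)=-\frac c2M(U_c)$ and $M(U_c)\ne0$. Their $c$-derivatives therefore cannot both vanish. Fix $K\in\{M,J\}$ with $\frac d{dc}K(U_c)\ne0$ at $c_*$. Its linearization at $U$ is
$$\ell(W)=-2\int\operatorname{Re}(\bar UW)\qquad\text{or}\qquad\ell(W)=\int\operatorname{Im}(\bar UW'+\bar WU').$$
This form is bounded on $Y$, and $\ell(\partial_cU)\ne0$.

Suppose the proposition fails for a sequence $u_l$ with $\sup_td(u_l(t),U)\to0$. By (5.1) with $c=c_*$, $K(u_l)\to K(U)$. So we can choose $c_l\to c_*$ with $K(U_{c_l})=K(u_l)$. Let $\varepsilon_l=u_l-U_{c_l}$ and $\mathcal N_l=\mathcal N(\varepsilon_l)$. Since $\varepsilon_l\not\equiv0$, (5.1) shows that $\mathcal N_l>0$.

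*Step 4: passage to the linear equation.* Put $W_l=\varepsilon_l/\mathcal N_l$. Translate in time so that $\int_0^1\|W_l\|^2_{L^2(-B,B)}\ge\frac12$. By (5.1) and (2.9), along a subsequence:

* $W_l\rightharpoonup W$ in $L^2_{loc}(\mathbb R;H^1_{loc})$;
* $\partial_yW_l\rightharpoonup W_y$ and $n_l/\mathcal N_l\rightharpoonup2\operatorname{Re}(\bar UW)$ in $L^2_{loc}(\mathbb R;L^2_\delta)$;
* $(a_l'-c_l)/\mathcal N_l\rightharpoonup\beta_1$ and $-\theta_l'/\mathcal N_l\rightharpoonup\beta_2$ in $L^2_{loc}$.

To identify the limits we used that $\varepsilon_l$ is bounded and tends to $0$ in $H^1_{loc}$, uniformly in $t$. For the same reason, the nonlinear terms disappear when we divide (2.8) and the identity $K(U_{c_l}+\varepsilon_l)=K(U_{c_l})$ by $\mathcal N_l$ and pass to the limit. For $K=J$, the quadratic term is bounded by $\|e^{-\delta|y|/2}\varepsilon_l\|_{L^2}\|\partial_yW_l\|_{L^2_\delta}$.

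Thus $W$ satisfies all hypotheses of Proposition 4.2, and $W=0$. On the other hand, $\partial_tW_l$ is bounded in $L^2(0,1;H^{-1}(-B,B))$. By the Aubin–Lions lemma, $W_l\to W$ strongly in $L^2((0,1)\times(-B,B))$. So $W\ne0$, a contradiction. ∎

## 6. Monotonicity between the solitons

Fix $\sigma'\in(\sigma,c_s)$. Let $\Psi(t)\in\mathcal T(\alpha)$ on a time interval starting at $0$, with $\alpha$ small and parameters as in (2.7). By (2.9) there is $s>0$, independent of $\alpha$, with
$$|a_k'|\le\sigma-s,\qquad a_{k+1}'-a_k'\ge2s.$$
Put $a_0=-\infty$ and $a_{N+1}=+\infty$. For $0\le k\le N$ define the gaps $\Omega_k=\{(t,x):a_k(t)<x<a_{k+1}(t)\}$, and let $r(t,x)=\min_k|x-a_k(t)|$.

If $A$ is large and $\alpha$ is small, $|\rho-1|$ is as small as we wish on $\{r\ge A\}$. Since $(1-\rho)f-F\sim c_s^2(1-\rho)^2/4$ as $\rho\to1$, there is $\kappa_1>0$ such that
$$T_0-\sigma'|q|\ge2\kappa_1\mathfrak e(\Psi)\qquad\text{on }\{r\ge A\}. \tag{6.1}$$

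Where $\Psi(t,x)\ne0$, define the momentum to the right of $x$ by
$$G(t,x)=\lim_{R\to\infty}\Big(\int_x^Rj-\arg\Psi(t,R)\Big)+\arg\Psi(t,x)\in\mathbb R/2\pi\mathbb Z.$$
This makes sense even if $\Psi$ has zeros to the right of $x$. The function $G$ is continuous. By (2.1) and (2.2), its local lifts satisfy $G_x=-q$ and $G_t=T$ in distributions. There is no contribution from infinity, because $T_0$ and $\ln\rho+1-\rho$ are $O(\mathfrak e)$ there. Letting $x\to-\infty$ shows likewise that $P(\Psi)$ is conserved.

On $\Omega_k\cap\{r\ge A\}$, the class $G-\sum_{i>k}P_i(c_i)$ has a continuous real representative $G_k$ with
$$|G_k(t,x)|\le Ce^{-\kappa r(t,x)}+o_{\alpha\to0}(1)\le1. \tag{6.2}$$
Indeed, for any $R\geq A$, the region $\{r\ge R\}$ contributes at most $C\int_{r\geq R}\mathfrak e\le C(\alpha^2+e^{-\kappa R})$ to $G$. Each interval $[a_i-R,a_i+R]$ with $i>k$ contributes $P_i(c_i)+O(e^{-\kappa R})+O_R(\alpha)$.

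Let $\zeta$ be a cutoff from $0$ to $1$ on $[A,A+1]$, and put $\zeta_k=\zeta(x-a_k)\zeta(a_{k+1}-x)$. Let $h(x)=\frac{\delta_0}\pi\operatorname{sech}(\delta_0x)$, so that $\int h=1$ and $|h''|\le\delta_0^2h$. Define
$$I_k(t,X)=\int h(x-X)\,\zeta_k(t,x)\,G_k(t,x)\,dx.$$

**Lemma 6.1.** *There are $\delta_0,C,C_1>0$, independent of $\alpha$, such that the following hold.*

*(i) Along any Lipschitz path $(t,X(t))$ in $\Omega_k$ with $|X'|\le\sigma'$,*
$$\frac d{dt}I_k(t,X(t))\ge\kappa_1\int h(x-X)\,\zeta_k\,\mathfrak e(\Psi)\,dx-Ce^{-\delta_0r(t,X)}.$$

*(ii) If $(t_1,x_1),(t_2,x_2)\in\Omega_k$ and $|x_2-x_1|\le\sigma'(t_2-t_1)$, then, with $r_i=r(t_i,x_i)$,*
$$I_k(t_2,x_2)\ge I_k(t_1,x_1)-C_1\big(e^{-\delta_0r_1}+e^{-\delta_0r_2}\big).$$

*Proof.* (i) The derivative equals
$$\int h\zeta_k(T_0-X'q)+\frac12\int(h\zeta_k)_{xx}(\ln\rho+1-\rho)+\int h\,(\partial_t\zeta_k+X'\partial_x\zeta_k)\,G_k.$$
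Terms containing a derivative of $\zeta_k$ are supported within distance $A+1$ of $a_k$ or $a_{k+1}$, so they are $O(e^{-\delta_0r(t,X)})$. The term containing $h''\zeta_k$ is absorbed by (6.1) when $\delta_0$ is small.

(ii) Let $\bar a=(a_k+a_{k+1})/2$, which is infinite for the two outer gaps. On $[t_1,t_2]$ put
$$X_+=\min\{x_1+\sigma'(t-t_1),\ x_2+\sigma'(t_2-t)\},\qquad X_-=\max\{x_1-\sigma'(t-t_1),\ x_2-\sigma'(t_2-t)\}.$$
The path $X=\max\{X_-,\min\{\bar a,X_+\}\}$ joins the two points and is $\sigma'$-Lipschitz. Since $\min\{\bar a,X_+\}\le X\le\max\{\bar a,X_-\}$, both $X-a_k$ and $a_{k+1}-X$ are at least $\min\{r_1+s(t-t_1),\ r_2+s(t_2-t)\}$. Integrate (i) along this path. ∎

**Lemma 6.2.** *Suppose $\Psi(t)\in\mathcal T(\alpha)$ for all $t\ge0$. There are numbers $I_k^\infty$ such that, as $t\to\infty$ and uniformly in $|x|\le\sigma t$,*
$$|I_k(t,x)-I_k^\infty|\le C_1e^{-\delta_0r(t,x)}+o(1)\qquad\text{for }(t,x)\in\Omega_k, \tag{6.3}$$
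$$\int_t^{t+1}\!\!\int_{x-1}^{x+1}\mathfrak e(\Psi)\le Ce^{-\delta_0r(t,x)}+o(1). \tag{6.4}$$

*Proof.* Put $I_k^\infty=\sup_{\Omega_k}(I_k-C_1e^{-\delta_0r})$, which is finite by (6.2). The upper bound on $I_k$ in (6.3) is immediate. For the lower bound, choose $(t_1,x_1)$ nearly attaining the supremum. Since $\sigma<\sigma'$, Lemma 6.1(ii) applies to all $(t,x)\in\Omega_k$ with $|x|\le\sigma t$ once $t$ is large.

If $r(t,x)\ge A+2+c_s$, integrate Lemma 6.1(i) over $[t,t+1]$ with $X\equiv x$ and use (6.3). This gives (6.4). For smaller $r$, (6.4) follows from the bound on $\int\mathfrak e$. ∎

## 7. Proof of Theorem 2

*Every limit is a soliton.* Fix $k$ and let $t_n\to\infty$. By §2.1, along a subsequence,
$$e^{-i\theta_k(t_n)}\Psi(t_n+t,\ x+a_k(t_n))$$
converges locally uniformly to a solution defined for all $t\in\mathbb R$. By (2.9), we may also assume that $a_k(t_n+t)-a_k(t_n)$ and $\theta_k(t_n+t)-\theta_k(t_n)$ converge to Lipschitz functions.

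Let $\tilde u(t)$ be the limit of $u_k(t_n+t)$. The other solitons escape to infinity. So (2.7) and weak lower semicontinuity give $d(\tilde u(t),U^k)\le C\alpha$ and $\langle\tilde u(t)-U^k,g_i\rangle=0$. By (6.4),
$$\int_t^{t+1}\!\!\int_{y-1}^{y+1}\mathfrak e(\tilde u)\le Ce^{-\delta_0|y|}\qquad\text{for all }t,y.$$
Since $\delta_0$ is independent of $\alpha$, Proposition 5.1 applies with $\delta_*=\delta_0/2$ when $\alpha$ is small. Hence $\tilde u\equiv U^k_c$ for some $c$.

The trajectory $u_k(t)$ is continuous and precompact for locally uniform convergence, so its limit set is connected. This set is therefore $\{U_c^k:c\in\mathcal I_k\}$ for an interval $\mathcal I_k$, which shrinks to $c_k$ as $\alpha\to0$.

*The limit is unique.* Suppose $u_k(t_n)\to U^k_c$, and let $R$ be large. Modulo $2\pi$,
$$G_{k-1}(t_n,a_k-R)-G_k(t_n,a_k+R)=\int_{-R}^Rj(u_k)-\arg u_k(R)+\arg u_k(-R)-P_k(c_k).$$
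As $n\to\infty$ and then $R\to\infty$, the right side tends to $P_k(c)-P_k(c_k)$.

In the same double limit, the oscillation of $G_k(t_n,a_k+\cdot)$ on $[R/2,3R/2]$ tends to $0$. This is because $G_x=-q$, and on that interval $q$ converges weakly to the momentum density of $U^k_c$. Hence $G_k(t_n,a_k+R)-I_k(t_n,a_k+R)\to0$, and similarly on the left. By (6.3),
$$P_k(c)-P_k(c_k)=I_{k-1}^\infty-I_k^\infty\pmod{2\pi}.$$
So $P_k$ is constant on $\mathcal I_k$. By hypothesis, $\mathcal I_k$ is a single point $c_k^+$.

*Conclusion.* We have shown that $u_k(t)\to V_k$ locally uniformly. With the bound on $\int\mathfrak e$ this gives (b). Then (2.9) with $c=c_k^+$ gives (a).

For (c), take $\varepsilon=u_k-V_k$ in (2.10), with the weight $R\chi(y/R)$, where $\chi\in C_c^\infty(-2,2)$ and $\chi(y)=y$ on $[-1,1]$. For fixed $R$, the right side of (2.10) tends to $0$ by (b). Integrating in time and using (6.4), we get
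$$\limsup_{t\to\infty}\int_t^{t+1}\!\!\int_{|y|<R}|\varepsilon_y|^2\le C\limsup_{t\to\infty}\int_t^{t+1}\!\!\int_{R<|y|<2R}|\varepsilon_y|^2\le C\big(e^{-\delta_0R}+e^{-\kappa R}\big).$$
The left side is nondecreasing in $R$, so it vanishes.

For (d), use (b) on $\{r\le R\}$. On $\{r\ge R,\ |x|\le\sigma t\}$, (6.4) and the uniform continuity of $\Psi$ show that $\limsup_{t\to\infty}\sup|1-\rho|$ tends to $0$ as $R\to\infty$. ∎

## 8. Orbital stability of chains and proof of Theorem 1

We need a Lyapunov inequality of the type used in [Ba, C]. We give a direct proof that includes black solitons.

**Lemma 8.1.** *Let $U$ be a soliton of speed $c_*$ with $P'(c_*)<0$. Let $p(u)\in(-\pi,\pi]$ represent $P(u)-P(U)$. There are $\alpha_1,C_2>0$ such that, on the set $\{d(u,U)\le\alpha_1\}$:*

*(i) $E(u)-E(U)\ge c_*p(u)-C_2\,p(u)^2$.*

*(ii) If $p(u_n)\to0$ and $E(u_n)\to E(U)$, then $d(u_n,U)\to0$ after suitable translations and phase shifts.*

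*Proof.* For small $\alpha_1$, $p(u)$ is small and $|u|$ is uniformly close to $|U|$. Let $R=|u|$. Let $R_0=R(x_0)$ be its minimum, or its maximum if $|U|>1$.

We choose $c$ near $c_*$ such that the extreme value of $|U_c|$ is $R_0$. If $U$ is black, §2.3 provides two such speeds $\pm|c|$. If $U$ is not black, then $c_*\ne0$: otherwise $\widetilde P(U_c)=\frac c2\int(1-\rho_c)^2/\rho_c$ would give $P'(0)>0$. So the simple zero of $N_c$ moves with nonzero velocity in $c$, and the required $c$ exists.

On the range of $R$ we have $N_c(R^2)\ge0$. Put $\Lambda_c(R)=\operatorname{sgn}(1-R)\sqrt{N_c(R^2)}/(2R)$, with $\Lambda_0(0)=\sqrt{F(0)}$. Completing squares gives
$$E(u)-c\widetilde P(u)=4\int_{R_0}^1\Lambda_c+\mathcal R(u),$$
$$\mathcal R(u)=\int\big(R'-\operatorname{sgn}(x-x_0)\Lambda_c(R)\big)^2+\int_{\{u\ne0\}}\rho\Big(\varphi'-\frac{c(\rho-1)}{2\rho}\Big)^2.$$
If $u$ has a zero, then $c=0$ and the term $c\widetilde P$ is omitted. For $U_c$ both squares vanish. We claim that
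$$E(u)-E(U_c)\ge c\big(p(u)-p(U_c)\big)+\mathcal R(u). \tag{8.1}$$

This holds with equality if $c=0$. It also holds with equality if $U$ is not black, since $\widetilde P$ is then continuous near $U$. In the remaining case,
$$\widetilde P(u)-\widetilde P(U_{\pm|c|})=p(u)-p(U_{\pm|c|})+2\pi n_\pm$$
with integers $n_\pm$. By (2.4),
$$\widetilde P(U_c)=c\int_{R_0^2}^1\frac{(1-\rho)^2\,d\rho}{\rho\sqrt{N_c(\rho)}}. \tag{8.2}$$
The substitution $\rho=R_0^2\tau$ shows that this tends to $\pm\int_1^\infty\frac{d\tau}{\tau\sqrt{\tau-1}}=\pm\pi$ as $c\to0^\pm$. Hence $n_-=n_++1$, so either $n_+\ge0$ or $n_-\le0$. Choosing the sign of $c$ accordingly proves (8.1).

Let $\Phi(c)=E(U_c)-c\,p(U_c)$. By (2.6), $\Phi'(c)=-p(U_c)$. So $\Phi'(c_*)=0$ and $\Phi''(c_*)=-P'(c_*)>0$. By (8.1) and Young's inequality, there is $\kappa_2>0$ with
$$E(u)\ge\Phi(c)+c\,p(u)+\mathcal R(u)\ge E(U)+c_*p(u)-C_2\,p(u)^2+\kappa_2(c-c_*)^2+\mathcal R(u).$$
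This proves (i).

In (ii), the same inequality gives $c\to c_*$ and $\mathcal R(u_n)\to0$. Translate so that $x_0=0$. Along a subsequence, $u_n\to u\in\mathcal E$ locally uniformly and $u_n'\rightharpoonup u'$. On the range of the $|u_n|^2$, $F(\rho)$ is comparable to $(1-\rho)^2$, so $E(u)\le E(U)$.

Where $u\ne0$, the limit satisfies $R'=\operatorname{sgn}(x)\Lambda_{c_*}(R)$ and $\varphi'=c_*(\rho-1)/(2\rho)$. Also $R(0)=|U(0)|$ is the extreme value of $R$. Therefore $u$ consists of the two halves of $U$, each with some constant phase, separated by an interval on which $|u|=|U(0)|$.

Since $F(|U(0)|^2)>0$ and $E(u)\le E(U)$, this interval is a point and $E(u)=E(U)$. Convergence of the energies now gives $d(u_n,u)\to0$, and so $p(u)=0$. The two phases agree: by continuity if $U$ is not black, and because $p(u)=0$ if it is. ∎

*Proof of Theorem 1.* By Theorem 2 and its proof, it suffices to show, for each small $\alpha$, that solutions starting in $\mathcal T(\alpha_0)$ stay in $\mathcal T(\alpha)$ when $\alpha_0$ is small enough. They are then global forward in time by §2.1.

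Suppose not. Then there are solutions $\Psi^n$ with $\Psi^n(0)\in\mathcal T(1/n)$ that first leave $\mathcal T(\alpha)$ at times $t_n$. On $[0,t_n]$ they lie in $\mathcal T(2\alpha)$, so §6 applies, and all gaps have length at least $n/2$. Below, $o(1)$ refers to $n\to\infty$.

For $1\le k<N$, the pigeonhole principle gives a point $x_k$ in the middle third of the $k$-th gap at time $t_n$ such that
$$\int_{|x-x_k|\le\sqrt n}\mathfrak e(\Psi^n(t_n))=o(1).$$
Put $x_0=-\infty$, $x_N=+\infty$ and $\Delta_k=G_k(t_n,x_k)$. Then $\Delta_N=0$, and $\Delta_0=o(1)$ by conservation of $P$.

For $1\leq k<N$, the choice of $x_k$ gives $\Delta_k=I_k(t_n,x_k)+o(1)$. Let $x_k^0$ be the point dividing the gap at time $0$ in the same ratio as $x_k$ does at time $t_n$. Then $|x_k-x_k^0|\le\sigma t_n$. Also $I_k(0,x_k^0)=o(1)$, by (6.2) with $1/n$ in place of $\alpha$. Lemma 6.1(ii) yields
$$\Delta_k\ge-o(1). \tag{8.3}$$

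Let $v_k$ equal $\Psi^n(t_n)$ on $(x_{k-1},x_k)$. Extend it beyond each finite endpoint with constant phase, and with modulus going linearly to $1$ over a unit interval. Then $v_k$ is within $C\alpha+o(1)$ of the orbit of $U^k$, and
$$p(v_k)=\Delta_{k-1}-\Delta_k,\qquad\sum_kE(v_k)=E(\Psi^n)+o(1)=\sum_kE(U^k)+o(1).$$
Sum Lemma 8.1(i) over $k$, and then sum by parts:
$$o(1)\ge\sum_{k=1}^{N-1}(c_{k+1}-c_k)\Delta_k-C\sum_{k=1}^{N-1}\Delta_k^2.$$
By (6.2), the $|\Delta_k|$ are as small as we wish when $\alpha$ is small and $n$ is large. Since $c_{k+1}>c_k$, this inequality and (8.3) force $\Delta_k\to0$ for all $k$.

Thus $p(v_k)\to0$. By Lemma 8.1(i) and the energy identity, $E(v_k)\to E(U^k)$ for each $k$. By Lemma 8.1(ii), each $v_k$ converges to the orbit of $U^k$, with centre at bounded distance from $a_k(t_n)$. Hence $\Psi^n(t_n)\in\mathcal T(\alpha/2)$ for large $n$, a contradiction. ∎

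## 9. Proof of Corollary 4

Here $F(\rho)=(1-\rho)^2\Gamma(\rho)$, where
$$\Gamma(\rho)=\sum_p\frac{b_p}{p+1}\sum_{i=0}^{p-1}(p-i)\rho^i$$
has nonnegative coefficients and $\Gamma(0)>0$. So $g(\rho)=4\rho\Gamma(\rho)$ is increasing on $[0,\infty)$, with $g(0)=0$ and $g(1)=c_s^2$. Since $N_c=(1-\rho)^2(g-c^2)$, there is exactly one soliton for each $|c|<c_s$, up to symmetries.

The function $\rho\Gamma'/\Gamma$ is nonnegative and nondecreasing, because $\ln\Gamma$ is convex in $\ln\rho$. Define $k$ on $[0,c_s^2]$ by
$$k(g(\rho))=\frac{1-\rho}{1+\rho\Gamma'(\rho)/\Gamma(\rho)}.$$
Then $k(0)=1$, $k(c_s^2)=0$ and $k'<0$. For $c>0$, the substitution $g(\rho)=c^2\tau$ in (8.2) gives
$$\widetilde P(U_c)=\int_1^{c_s^2/c^2}\frac{k(c^2\tau)}{\tau\sqrt{\tau-1}}\,d\tau,\qquad\text{so}\qquad P'(c)=2c\int_1^{c_s^2/c^2}\frac{k'(c^2\tau)}{\sqrt{\tau-1}}\,d\tau<0.$$
As $\widetilde P(U_c)$ is odd in $c$, $P'(c)<0$ for $c<0$ too. Finally, $k\le1$ gives $\widetilde P(U_c)\le\pi-2c/c_s$ for $c>0$, while $\widetilde P(U_c)\to\pi$ as $c\downarrow0$. Hence $P'(0)\le-2/c_s<0$. ∎
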